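\documentclass[english]{amsart}

\usepackage{babel}
\usepackage{amsmath,amssymb,amsfonts}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\title{Minimal classes and direct factors of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

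\begin{document}

\begin{abstract}
For every complex abelian variety $A$, the Poincar\'e bundle defines a minimal curve class on $A \times \hat A$. Let $e(A)$ be the least positive integer whose product with this class is algebraic, so that $e(A)=1$ exactly when $A$ is a direct factor of a product of Jacobians. We show that every prime $p<g$ divides $e(A)$ for some $A$ of dimension $g$: it suffices to divide a product of $g$ very general elliptic curves by a subgroup of order $p$. Earlier examples required $p \leq g/2$. We also show that all primes $p \leq g/2$ divide $e(A)$ when $A$ is very general of an arbitrary polarisation type. The obstruction is a class in coherent cohomology in characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(A,\Theta)$ be a complex principally polarised abelian variety of dimension $g$. The minimal classes $\Theta^k/k!$ are integral Hodge classes. On a Jacobian they are represented by the varieties $W_d(C)$, and on the intermediate Jacobian $J(X)$ of a smooth cubic threefold the class $\Theta^3/3!$ is represented by the Fano surface \cite{CG72}. Debarre \cite{Deb95} conjectured that, for $\Theta$ irreducible and $2 \leq k \leq g-1$, these are the only {\em effective} representatives up to sign and translation. H\"oring \cite{Ho10} confirmed this on $J(X)$ for generic $X$ by a degeneration argument.

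One can also ask whether a minimal class is represented by an algebraic cycle at all. For the curve class on $J(X)$ this is equivalent to the universal triviality of $CH_0(X)$ \cite{Vo17}. Engel, de Gaay Fortman and Schreieder \cite{EGFS25} proved that no odd multiple of the minimal curve class is algebraic on a very general $J(X)$, or on a very general $(A,\Theta)$ with $g \geq 4$. Their method, based on toric degenerations and matroids, was then extended to other primes.

\begin{theorem} \cite[Thm.1.1]{ES26} \label{theoremES}
Let $(A,\Theta)$ be a very general principally polarised abelian variety of dimension $g$. If $m \frac{\Theta^{g-1}}{(g-1)!}$ is algebraic, then $m$ is divisible by every prime $p \leq g/2$.
\end{theorem}

The question has a natural form that needs no polarisation. If $A$ is any complex abelian variety of dimension $g$ and $\sP$ is the Poincar\'e bundle, then $A \times \hat A$ carries the minimal curve class
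\[
\mu_A := \frac{c_1(\sP)^{2g-1}}{(2g-1)!}.
\]
Let $e(A)$ be the least positive integer such that $e(A) \mu_A$ is algebraic. It is also the least positive integer such that multiplication by $e(A)$ on $A$ factors through a product of Jacobians (Lemma \ref{lemmaclasses}). This circle of ideas is due to Beckmann and de Gaay Fortman \cite{BdGF23} and to Voisin \cite{Vo24}. Clearly $e(A)$ divides $(2g-1)!$, and one would like to know which primes really occur. Theorem \ref{theoremES} provides the primes $p \leq g/2$. Our main result provides all the primes $p<g$, and it does so with abelian varieties that differ from a product of Jacobians by an isogeny of prime degree.

\begin{theorem} \label{maintheorem}
Let $p$ be a prime and let $g>p$. Let $E_1, \ldots, E_g$ be complex elliptic curves whose $j$-invariants are algebraically independent over $\Q$, and let $P_i \in E_i$ be points of order $p$. Then
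\[
A := (E_1 \times \ldots \times E_g)/\langle (P_1, \ldots, P_g) \rangle
\]
satisfies $e(A)=p$. In particular $A$ is not a direct factor of a product of Jacobians, and the integral Hodge conjecture fails for one-cycles on $A \times \hat A$.
\end{theorem}

These varieties carry many polarisations, so we obtain information on the very general member of every moduli space of polarised abelian varieties.

\begin{theorem} \label{theoremtypes}
Let $A$ be a very general complex abelian variety of dimension $g$ with a polarisation of type $(d_1 | \ldots | d_g)$. A prime $p$ divides $e(A)$ in each of the following cases:
\begin{enumerate}
\item $p<g$, and $p$ divides $d_g/d_p$ or $d_{g-p+1}/d_1$;
\item $p \leq g/2$, with no condition on the type.
\end{enumerate}
\end{theorem}

For instance, if $d$ is the product of the primes $p<g$ and the type is $(1,\ldots,1,d)$, then $d$ divides $e(A)$. Thus $e(A) \geq \exp(g+o(g))$, whereas Theorem \ref{theoremES} yields $\exp(g/2+o(g))$. We use Theorem \ref{theoremES} only in case (2), for the primes that do not divide $d_g/d_1$.

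For the two families that carry effective minimal classes we get exact values.

\begin{corollary} \label{corollaryjacobians}
If $C$ is a very general curve of genus $g$ and $P \in J(C)$ has prime order $p<g$, then $e(J(C)/\langle P \rangle)=p$. If $X$ is a very general cubic threefold and $P \in J(X)$ has order three, then $e(J(X)/\langle P \rangle)=6$.
\end{corollary}

Let us state the limits of these results. They concern algebraic classes and do not settle Debarre's conjecture, nor do they improve Theorem \ref{theoremES} for principal polarisations. We also leave open whether a prime $g \leq p<2g$ can divide $e(A)$. By Lemma \ref{lemmaclasses}, such a prime would divide the degree of every polarisation of $A$.

\medskip

\begin{center}
{\bf Idea of the proof and structure of the paper.}
\end{center}

For a family of curves the higher direct images $R^i \varphi_* \sO$ vanish when $i \geq 2$, so no differential of the Leray spectral sequence arrives in the row $R^1 \varphi_* \sO$. A family of direct factors of Jacobians inherits this property after a base change. This gives the following criterion, in which $e$ is defined by factorisations through Jacobians.

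\begin{theorem} \label{theoremcriterion}
Let $B$ be a normal projective variety of dimension $n$ over an algebraically closed field, and let $\pi: \sA \rightarrow B$ be an abelian scheme with geometric generic fibre $\sA_{\bar\eta}$. Let $\sF$ be a vector bundle on $B$, and let $\xi$ be an element of the kernel of the edge map
\begin{equation} \label{formulaedge}
H^n(B, R^1 \pi_* \sO_{\sA} \otimes \sF) \rightarrow H^{n+1}(\sA, \pi^* \sF).
\end{equation}
Then there is an alteration $\rho: B' \rightarrow B$ such that $e(\sA_{\bar\eta}) \cdot \rho^* \xi=0$.
\end{theorem}

In characteristic zero the edge map is injective, so the criterion is empty. We therefore degenerate to characteristic $p$. When the curves $E_i$ become supersingular, the subgroup $\langle (P_1, \ldots, P_g) \rangle$ shrinks to a copy of $\alpha_p$ whose direction can be prescribed. The resulting quotients form a family of the kind introduced by Moret-Bailly \cite{MB81} and studied over higher-dimensional bases by R\"ossler and Schr\"oer \cite{RS22}. Over $\PP^p$ the dual family has the property that $\pi^* \sO(-1)$ has no cohomology at all, while $R^1 \pi_* \sO_{\sA}(-1)$ surjects onto the canonical bundle of $\PP^p$. The top cohomology class of this canonical bundle survives every alteration, which forces $p$ to divide $e$.

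The survival statement is a standard tight closure argument \cite{HH90}, and a special case of results of Bhatt \cite{Bh12}. The idea of looking for a differential from $R^p$ to $R^1$ was suggested by Petrov's work on non-decomposable de Rham complexes \cite{Pe23}.

Section \ref{sectionobjects} collects the properties of $e$ and describes the family over $\PP^p$. In Section \ref{sectioncriterion} we prove Theorem \ref{theoremcriterion} and apply it to this family. In Section \ref{sectiondegeneration} we return to characteristic zero. The appendix shows that $p<g$ is exactly the range in which our obstruction can be non-zero.

\medskip

\begin{center}
{\bf Notation}
\end{center}

A variety is an integral separated scheme of finite type over an algebraically closed field. An alteration is a projective, surjective and generically finite morphism of varieties; it may be inseparable. A Jacobian is the Jacobian of a smooth connected projective curve. We write $\hat A$ for the dual of an abelian variety or abelian scheme $A$.

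A cohomology class is algebraic if it is a $\Z$-linear combination of classes of subvarieties. All the complex moduli spaces that we use are defined over $\bar\Q$. A complex point is very general if it lies over the generic point of this model.

\section{The objects}
\label{sectionobjects}

\subsection{The Jacobian exponent}

\begin{definition} \label{definitionexponent}
Let $A$ be an abelian variety over an algebraically closed field. Consider the integers $m$ for which there are a product of Jacobians $J$ and homomorphisms $\alpha: A \rightarrow J$ and $\beta: J \rightarrow A$ with $\beta \circ \alpha = m \cdot \id_A$. They form an ideal of $\Z$. Its positive generator $e(A)$ is called the Jacobian exponent of $A$.
\end{definition}

The ideal is non-zero because $A$ is an isogeny factor of a Jacobian. The following properties are immediate from the definition and the self-duality of Jacobians:
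\begin{enumerate}
\item[(a)] $e(\hat A)=e(A)$;
\item[(b)] $e(A)$ divides $e(A \times A')$;
\item[(c)] if there is an isogeny between $A$ and $A'$, in either direction, whose kernel is killed by $m$, then $e(A)$ divides $m \cdot e(A')$.
\end{enumerate}

The next lemma relates $e(A)$ to minimal classes. The arguments are well known, cf. \cite{BdGF23,Vo24}.

\begin{lemma} \label{lemmaclasses}
Let $A$ be a complex abelian variety of dimension $g$.
\begin{enumerate}
\item The class $m \mu_A$ is algebraic if and only if $e(A)$ divides $m$.
\item If $A$ has a polarisation of type $(d_1|\ldots|d_g)$, then $e(A)$ divides $(g-1)! \, d_1 \cdots d_g$.
\item Let $\Theta$ be a principal polarisation and set $\gamma:=\Theta^{g-1}/(g-1)!$. If $m \gamma$ is algebraic, then $e(A)$ divides $m$. Conversely, $e(A)^2 \gamma$ is algebraic.
\end{enumerate}
\end{lemma}

{\bf Proof.}
Let $T$ be a complex abelian variety. A class $z \in H_2(T,\Z)=\bigwedge^2 H_1(T,\Z)$ defines by contraction a map
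\[
H_1(\hat T,\Z)=H^1(T,\Z) \rightarrow H_1(T,\Z).
\]
If $z=w_*[C]$ for a morphism $w: C \rightarrow T$ from a smooth projective curve, this map is induced, up to a universal sign, by $w_* \circ w^*: \hat T \rightarrow J(C) \rightarrow T$. Hence an algebraic class $z$ defines a homomorphism $\hat T \rightarrow T$ that factors through a product of Jacobians.

Take $T=A$, and let $\ell$ be a polarisation of type $(d_1|\ldots|d_g)$ with associated isogeny $\lambda: A \rightarrow \hat A$. In a symplectic basis one sees that $\ell^{g-1}$ defines the homomorphism $\pm (g-1)! \, d_1 \cdots d_g \, \lambda^{-1}$. Composing with $\lambda$ gives (2) and the first assertion of (3).

Now take $T=A \times \hat A$. Up to sign, $\mu_A$ is the identity element of
\[
H_1(A,\Z) \otimes H_1(\hat A,\Z) = \mathrm{End}(H_1(A,\Z)).
\]
The component $A \rightarrow A$ of the homomorphism defined by $m \mu_A$ is therefore $\pm m \cdot \id_A$, which gives one implication of (1). For the other, write $m \cdot \id_A=\sum \beta_i \circ \alpha_i$ with $\alpha_i: A \rightarrow J(C_i)$ and $\beta_i: J(C_i) \rightarrow A$. Choose morphisms $v_i: C_i \rightarrow A$ and $u_i: C_i \rightarrow \hat A$ such that $v_{i*}=\beta_i$ and $u_i^*=\alpha_i$. Then the cycle
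\[
\sum_i \big( (v_i,u_i)_* C_i - (v_i,0)_* C_i - (0,u_i)_* C_i \big)
\]
has class $\pm m \mu_A$.

Finally let $\beta \circ \alpha=e(A) \cdot \id_A$ be a factorisation through a product of Jacobians $J$. The integral Hodge conjecture holds for one-cycles on $J$ \cite[Thm.1.2]{BdGF23}. Thus $\alpha_* \gamma$ is algebraic, and so is $\beta_* \alpha_* \gamma=e(A)^2 \gamma$.
$\square$

\subsection{A Moret-Bailly family and its dual}
\label{subsectionfamily}

Let $k:=\bar\FF_p$, let $E$ be a supersingular elliptic curve over $k$, and set $Y:=E^{p+1}$. Let $B \simeq \PP^p$ be the space of lines in $\Lie Y$, with its tautological subbundle $\sO_B(-1) \subset \Lie Y \otimes \sO_B$.

For a line bundle $L$ on $B$ we denote by $\alpha_L$ the kernel of the relative Frobenius of the vector group whose sheaf of sections is $L$. It is a form of $\alpha_p$, with Lie algebra $L$ and coordinate ring $\bigoplus_{j=0}^{p-1} L^{-j}$. The pairing $(x,y) \mapsto \sum_{j<p} (xy)^j/j!$ identifies its Cartier dual with $\alpha_{L^{-1}}$.

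Since $E$ is supersingular, the Frobenius kernel of $Y$ is $\alpha_p^{p+1}$, which is also the Frobenius kernel of the vector group $\Lie Y$. Hence $K:=\alpha_{\sO_B(-1)}$ is a finite flat subgroup scheme of $Y \times B$. We set
\[
\sM := (Y \times B)/K,
\]
and we denote by $\pi: \sA \rightarrow B$ the dual abelian scheme of $\sM$. Note that $R^1 \pi_* \sO_{\sA} \simeq \Lie \sM$.

\begin{lemma} \label{lemmaacyclic}
We have $H^i(\sA, \pi^* \sO_B(-1))=0$ for every $i$.
\end{lemma}

{\bf Proof.}
The dual of the quotient map $Y \times B \rightarrow \sM$ is an isogeny $q: \sA \rightarrow \hat Y \times B$. Its kernel is the Cartier dual of $K$, so $q$ is a torsor under $G:=\alpha_{\sO_B(1)}$. The vector bundle $q_* \sO_{\sA}$ is associated with this torsor and the regular representation $\bigoplus_{j=0}^{p-1} \sO_B(-j)$ of $G$.

Translations preserve the degree of a polynomial and its leading term. Thus the regular representation has a $G$-stable filtration with graded pieces $\sO_B(-j)$, on which $G$ acts trivially. It follows that $q_* \sO_{\sA}$ has a filtration whose graded pieces are the pull-backs of $\sO_B(-j)$, for $0 \leq j \leq p-1$.

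After twisting by $\sO_B(-1)$ the graded pieces are
\[
\sO_{\hat Y} \boxtimes \sO_B(-1), \ \ldots, \ \sO_{\hat Y} \boxtimes \sO_B(-p).
\]
Since $B \simeq \PP^p$, none of them has any cohomology by the K\"unneth formula.
$\square$

\medskip

The Lie algebra of $\sM$ is computed in \cite{RS22}. We need only the following part of that computation.

\begin{lemma} \label{lemmalie}
There is a surjection $R^1 \pi_* \sO_{\sA} \rightarrow \sO_B(-p)$.
\end{lemma}

{\bf Proof.}
Let $I \subset \fm \subset \sO_{Y \times B}$ be the ideals of $K$ and of the zero section. The quotient map $Y \times B \rightarrow \sM$ is flat and $K$ is the preimage of the zero section, so $(\Lie \sM)^* \simeq I/\fm I$.

As $K$ is killed by Frobenius, we have $f^p \in I$ for every $f \in \fm$. Moreover $f^p \in \fm I$ if $f \in \fm^2+I$. Since $\fm/(\fm^2+I) \simeq (\Lie K)^* = \sO_B(1)$, the $p$-linear map $f \mapsto f^p$ defines a linear map
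\[
\sO_B(p) \rightarrow I/\fm I.
\]
Near any point of the zero section there are generators $y_0, \ldots, y_p$ of $\fm$ such that $I=(y_0^p, y_1, \ldots, y_p)$. These $p+1$ generators of $I$ give a basis of $I/\fm I$. Hence $\sO_B(p)$ is a subbundle of $(\Lie \sM)^*$, and we conclude by dualising.
$\square$

\section{Proof of Theorem \ref{theoremcriterion}}
\label{sectioncriterion}

{\bf Proof.}
Set $V:=R^1 \pi_* \sO_{\sA}$. In the Leray spectral sequence for $\pi^* \sF$ the columns of index greater than $n$ vanish. Therefore $E_\infty^{n,1}$ is both a quotient of $E_2^{n,1}=H^n(B,V \otimes \sF)$ and a subspace of $H^{n+1}(\sA,\pi^* \sF)$. This defines the edge map (\ref{formulaedge}). The same definition applies to any proper morphism to a variety of dimension $n$, and it is compatible with pull-back in commutative squares of such morphisms.

Set $m:=e(\sA_{\bar\eta})=e(\hat\sA_{\bar\eta})$. There are smooth projective curves $C_i$ of positive genus over $\bar\eta$, and homomorphisms
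\[
\alpha_i: \hat\sA_{\bar\eta} \rightarrow \Pic^0(C_i), \qquad \beta_i: \Pic^0(C_i) \rightarrow \hat\sA_{\bar\eta},
\]
such that $\sum \beta_i \circ \alpha_i=m \cdot \id$.

{\it Step 1. Extension over an alteration.}
Choose a point on each $C_i$. All these data are defined over a finite extension of the function field of $B$. The stack of stable pointed curves is proper and admits a finite surjection from a scheme (cf. \cite[2.24]{dJ96}). Hence there is an alteration $\rho: B' \rightarrow B$, with $B'$ normal, such that the data are defined over the function field of $B'$ and each $C_i$ extends to a stable pointed curve $\varphi_i: \sC_i \rightarrow B'$.

Set $\sA':=\sA \times_B B'$. The scheme $\Pic^0(\sC_i/B')$ is semi-abelian with Lie algebra $R^1 \varphi_{i*} \sO_{\sC_i}$ \cite[9.4/1, 8.4/1]{BLR90}. A homomorphism between the generic fibres of two semi-abelian schemes over a normal variety extends uniquely over the whole base \cite[I, Prop.2.7]{FC90}. So we get
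\[
\alpha_i: \hat\sA' \rightarrow \Pic^0(\sC_i/B'), \qquad \beta_i: \Pic^0(\sC_i/B') \rightarrow \hat\sA',
\]
and the relation $\sum \beta_i \circ \alpha_i=m \cdot \id$ still holds.

{\it Step 2. The curves map to $\sA'$.}
The homomorphism $\alpha_i$ corresponds to a line bundle on $\sC_i \times_{B'} \hat\sA'$, rigidified along the marked section of $\sC_i$. Since $\alpha_i(0)=0$, it is also trivial along the zero section of $\hat\sA'$. Viewed as a family of line bundles on $\hat\sA'$, it defines a morphism $u_i: \sC_i \rightarrow \Pic(\hat\sA'/B')$. The marked section maps to zero and the fibres of $\varphi_i$ are connected, so $u_i$ takes values in $\Pic^0(\hat\sA'/B')=\sA'$.

By construction $\alpha_i$ is the pull-back of line bundles by $u_i$. Its differential is therefore the pull-back
\[
u_i^*: \rho^* V \rightarrow R^1 \varphi_{i*} \sO_{\sC_i},
\]
and we have
\begin{equation} \label{formularetraction}
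\sum_i \Lie(\beta_i) \circ u_i^* = m \cdot \id_{\rho^* V}.
\end{equation}

{\it Step 3. Comparison of the edge maps.}
The morphism $\sC_i \rightarrow \sA' \rightarrow \sA$ lies over $\rho$, so it gives a commutative diagram
\[
\begin{array}{ccc}
H^n(B, V \otimes \sF) & \longrightarrow & H^{n+1}(\sA, \pi^* \sF) \\[1ex]
\big\downarrow & & \big\downarrow \\[1ex]
H^n(B', R^1 \varphi_{i*} \sO_{\sC_i} \otimes \rho^* \sF) & \longrightarrow & H^{n+1}(\sC_i, \varphi_i^* \rho^* \sF)
\end{array}
\]
whose left arrow is $u_i^* \circ \rho^*$. The differentials arriving in position $(n,1)$ come from the rows of index at least two, and these rows vanish for a family of curves. Thus the bottom arrow is injective.

Since $\xi$ is killed by the top arrow, we get $u_i^* \rho^* \xi=0$ for every $i$. By (\ref{formularetraction}) this implies $m \cdot \rho^* \xi=0$.
$\square$

\medskip

We have no control on the degree of $\rho$, which may be divisible by $p$. The following classical lemma (cf. \cite{HH90,Bh12}) shows that this does not matter.

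\begin{lemma} \label{lemmasurvival}
Let $\rho: B' \rightarrow \PP^n$ be an alteration in characteristic $p>0$, with $n \geq 1$. Then the pull-back
\[
H^n(\PP^n, \sO(-n-1)) \rightarrow H^n(B', \rho^* \sO(-n-1))
\]
is injective.
\end{lemma}

{\bf Proof.}
Choose a non-constant homogeneous polynomial $c$ such that, over the affine open set $U:=\{c \neq 0\}$, the morphism $\rho$ is finite and $\sO_U \rightarrow (\rho_* \sO_{B'})|_U$ has a retraction $r$. The complex $R\rho_* \sO_{B'}$ is perfect because $\PP^n$ is smooth. Hence
\[
\Hom\big((R\rho_* \sO_{B'})|_U, \sO_U\big)= \varinjlim_j \Hom\big(R\rho_* \sO_{B'}, \sO(j \deg c)\big).
\]
After replacing $c$ by a power, $c \cdot r$ extends to a morphism $R\rho_* \sO_{B'} \rightarrow \sO(\deg c)$. Its composition with $\sO \rightarrow R\rho_* \sO_{B'}$ is multiplication by $c$. Thus $c$ annihilates the kernel $N$ of
\[
\bigoplus_{a \in \Z} H^n(\PP^n, \sO(a)) \rightarrow \bigoplus_{a \in \Z} H^n(B', \rho^* \sO(a)).
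\]
Since $\rho$ commutes with the absolute Frobenius, $N$ is stable under the action of Frobenius.

The group $H^n(\PP^n,\sO(-n-1))$ is spanned by the \v{C}ech class of $(x_0 \cdots x_n)^{-1}$. If this class were in $N$, then the class of $c \cdot (x_0 \cdots x_n)^{-q}$ would vanish for every power $q$ of $p$. This means that $c \in (x_0^q, \ldots, x_n^q)$, which is impossible for $q>\deg c$.
$\square$

\begin{proposition} \label{propositioncharp}
Let $\sM \rightarrow B \simeq \PP^p$ be the family of Subsection \ref{subsectionfamily}. Then $p$ divides $e(\sM_{\bar\eta})$.
\end{proposition}

{\bf Proof.}
We apply Theorem \ref{theoremcriterion} to the dual family $\sA$, with $n=p$ and $\sF=\sO_B(-1)$. The functor $H^p(B,-)$ is right exact, so Lemma \ref{lemmalie} gives a surjection
\[
H^p(B, R^1 \pi_* \sO_{\sA} \otimes \sO_B(-1)) \rightarrow H^p(B, \sO_B(-p-1)) \simeq k.
\]
Let $\xi$ be a class with non-zero image. By Lemma \ref{lemmasurvival} we have $\rho^* \xi \neq 0$ for every alteration $\rho$. On the other hand $\xi$ is in the kernel of the edge map, whose target is zero by Lemma \ref{lemmaacyclic}. Theorem \ref{theoremcriterion} shows that the integer $e(\sA_{\bar\eta})=e(\sM_{\bar\eta})$ is zero in $k$.
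$\square$

\section{The degeneration argument}
\label{sectiondegeneration}

\subsection{Technical setup}

We first check that the Jacobian exponent behaves well under specialisation.

\begin{lemma} \label{lemmaspecialisation}
The Jacobian exponent is invariant under extension of algebraically closed fields. If $\sA \rightarrow S$ is an abelian scheme over an integral noetherian scheme, then $e(\sA_{\bar s})$ divides $e(\sA_{\bar\eta})$ for every geometric point $\bar s$ of $S$.
\end{lemma}

{\bf Proof.}
Suppose first that $S$ is the spectrum of a discrete valuation ring, and that $\bar s$ and $\bar\eta$ are given by algebraic closures of the residue field and the fraction field. Let $\beta \circ \alpha=m \cdot \id$ be a factorisation through $J=\prod J(C_i)$ over $\bar\eta$. After a finite extension of the fraction field, these data are defined over it and the curves $C_i$ have semistable reduction.

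Let $J_0$ be the identity component of the geometric special fibre of the N\'eron model of $J$. It is an extension
\[
0 \rightarrow T \rightarrow J_0 \rightarrow J' \rightarrow 0,
\]
where $T$ is a torus and $J'$ is the product of the Jacobians of the normalised components of the special fibres of the curves \cite[9.2/8, 9.7/2]{BLR90}. By the N\'eron property, $\alpha$ and $\beta$ induce homomorphisms $\sA_{\bar s} \rightarrow J_0 \rightarrow \sA_{\bar s}$ with composition $m \cdot \id$. The second one is trivial on $T$. Hence $m \cdot \id$ factors through $J'$.

Next let $A$ be defined over an algebraically closed field $k_0$. A factorisation over a larger field is defined over the function field of a normal $k_0$-variety. If this variety has positive dimension, the first part applied at a prime divisor lowers the transcendence degree. By induction we get a factorisation over $k_0$ with the same $m$, which proves the first statement.

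In general, the local ring of a non-generic point of $S$ is dominated by a discrete valuation ring of the function field, so the second statement follows.
$\square$

\medskip

We now lift the generic fibre of $\sM$ to characteristic zero.

\begin{lemma} \label{lemmalift}
Let $g>p$. There are an algebraically closed field $L$ of characteristic zero, elliptic curves $E_1, \ldots, E_g$ over $L$, and points $P_i \in E_i(L)$ of order $p$, such that $p$ divides the Jacobian exponent of $(\prod E_i)/\langle (P_1, \ldots, P_g) \rangle$.
\end{lemma}

{\bf Proof.}
We keep the notation of Subsection \ref{subsectionfamily}. Let $\kappa$ be an algebraic closure of $k(B)$ and set
\[
R:=W(\kappa)[\varpi]/(\varpi^{2p}-p).
\]
This is a complete discrete valuation ring with uniformiser $\varpi$ and residue field $\kappa$.

{\it Step 1. Points of order $p$ with prescribed coordinate.}
Consider the universal deformation of $E$ over $W(k)[[t]]$, and let $y$ be a parameter of its formal group. Modulo $p$, multiplication by $p$ is a power series in $y^p$, so
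\[
[p](y)=p \, y \, a(t,y) + h(t) \, y^p + y^{2p} \, b(t,y)
\]
for power series $a,b,h$ over $W(k)$. The reduction of $h$ is the Hasse invariant. By Igusa's theorem it has a simple zero at $t=0$ \cite[12.4]{KM85}.

Let $z \in R$ have valuation one or two. Then $p/z^{p-1} \in \varpi R$, and
\[
z^{-p} \, [p](z) = h(t) + \frac{p}{z^{p-1}} \, a(t,z) + z^p \, b(t,z)
\]
is an element of $R[[t]]$ that is congruent to $h(t)$ modulo $\varpi$. By Weierstrass preparation it has a root in $\varpi R$. This root defines a lifting of $E_\kappa$ to $R$ whose formal group contains a point of order $p$ with coordinate $z$.

{\it Step 2. The limit of the cyclic subgroup.}
The parameter $y$ identifies $\Lie Y$ with $k^{p+1}$. Let $(x_1: \ldots : x_{p+1}) \in B(\kappa)$ be the geometric generic point, normalised by $x_1=1$. Set $z_i:=\varpi [x_i]$ for $i \leq p+1$, where $[x_i]$ is the Teichm\"uller lift, and $z_i:=\varpi^2$ for $i>p+1$. Step 1 gives elliptic curves $E_i$ over $R$ with parameters $y_i$, and points $P_i$ of order $p$ with $y_i(P_i)=z_i$.

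Let $G \subset \prod E_i$ be the closure of the subgroup of the generic fibre generated by $P:=(P_1, \ldots, P_g)$. It is a finite flat subgroup scheme of order $p$. The equations $y_i=(z_i/\varpi) s$ define a morphism
\[
Z:=\Spec R[s]/(s^2-\varpi s) \rightarrow \prod E_i,
\]
which is a closed immersion because $y_1=s$. The scheme $Z$ is flat over $R$ with generic fibre $\{0,P\}$, so $Z \subset G$. Looking at the special fibre, we see that $\Lie G_\kappa$ contains the vector
\[
(x_1, \ldots, x_{p+1}, 0, \ldots, 0).
\]
A group scheme of order $p$ with non-zero Lie algebra is killed by Frobenius, and its Lie algebra is a line. Subgroup schemes killed by Frobenius are determined by their Lie algebras \cite[\S 14]{Mu70}. Hence $G_\kappa=K_{\bar\eta} \times 0$.

The abelian scheme $(\prod E_i)/G$ therefore has special fibre $\sM_{\bar\eta} \times E_\kappa^{g-p-1}$. Its Jacobian exponent is divisible by $p$, by Proposition \ref{propositioncharp} and property (b). We conclude by Lemma \ref{lemmaspecialisation}, taking for $L$ an algebraic closure of the fraction field of $R$.
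$\square$

\subsection{Proof of Theorem \ref{maintheorem}}

Let $S$ be the $g$-th power of the modular curve $Y_1(4p)$ over $\Q$. It is an integral scheme parametrising $g$ elliptic curves $E_i$ with points $Q_i$ of order $4p$. Over $S$ we form the abelian scheme
\[
\Big(\prod E_i\Big)/\langle (4Q_1, \ldots, 4Q_g) \rangle.
\]
Over an algebraically closed field of characteristic zero, every point of order $p$ is four times a point of order $4p$. So the variety of Lemma \ref{lemmalift} is a geometric fibre of this family. The variety $A$ of the theorem is also a geometric fibre, and it lies over the generic point because the $j$-invariants are algebraically independent. By Lemma \ref{lemmaspecialisation}, $p$ divides $e(A)$.

Conversely $e(A)$ divides $p \cdot e(\prod E_i)=p$ by property (c). The assertion on the Hodge conjecture follows from Lemma \ref{lemmaclasses}(1).
$\square$

\subsection{Proof of Theorem \ref{theoremtypes}}

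The moduli space of complex abelian varieties with a polarisation of given type is irreducible, and a finite cover of it carries a universal family. By Lemma \ref{lemmaspecialisation} it is enough to find {\em one} abelian variety of the given type whose Jacobian exponent is divisible by $p$.

Let $M$ be a variety as in Theorem \ref{maintheorem}, of dimension $p+1$. Choose symplectic bases $a_i,b_i$ of $H_1(E_i,\Z)$ such that $P_i=a_i/p$. For positive integers $m_1, \ldots, m_{p+1}$, multiply the principal polarisation of $E_i$ by $m_i$. We get an alternating form on $\bigoplus H_1(E_i,\Q)$ with $\langle a_i,b_i \rangle=m_i$, which defines a polarisation on every lattice on which it is integral.

\smallskip
{\it Claim. Let $(\delta_1|\ldots|\delta_{p+1})$ be a type. If $p \delta_1$ divides $\delta_2$, then $M$ has a polarisation of this type. If $p \delta_p$ divides $\delta_{p+1}$, then so does $\hat M$.}
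\smallskip

In the first case take $m_1=p\delta_1$ and $m_i=\delta_i$ for $i \geq 2$. The pairs
\[
\Big( \frac{a_1+\ldots+a_{p+1}}{p}, \ b_1 \Big), \qquad \Big( a_i, \ b_i-\frac{\delta_i}{p \delta_1} b_1 \Big) \quad (2 \leq i \leq p+1)
\]
form a symplectic basis of $H_1(M,\Z)$ of the required type.

In the second case take $m_i=\delta_i$ for $i \leq p$ and $m_{p+1}=\delta_{p+1}/p$. The lattice $H_1(\hat M,\Z)$ is generated by the $a_i$ and by the integral combinations $\sum c_i b_i$ with $\sum c_i \equiv 0 \bmod p$. The pairs
\[
( a_i, \ b_i-b_{p+1} ) \quad (1 \leq i \leq p), \qquad \Big( a_{p+1}+\sum_{i=1}^{p} \frac{\delta_{p+1}}{p \delta_i} a_i, \ p \, b_{p+1} \Big)
\]
form a symplectic basis of the required type. This proves the claim.

\smallskip
{\it Case (1).}
If $p$ divides $d_{g-p+1}/d_1$, apply the claim to $(d_1, d_{g-p+1}, \ldots, d_g)$. If $p$ divides $d_g/d_p$, apply it to $(d_1, \ldots, d_p, d_g)$. Then multiply $M$ or $\hat M$ by $g-p-1$ elliptic curves whose polarisations have the remaining $d_i$ as degrees. The product has type $(d_1|\ldots|d_g)$, and $p$ divides its Jacobian exponent by properties (a) and (b).

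\smallskip
{\it Case (2).}
Since $p \leq g/2$, the integer $d_p$ divides $d_{g-p+1}$. If $p$ divides $d_g/d_1=(d_g/d_p)(d_p/d_1)$, we are therefore in case (1).

Otherwise let $A_0$ be a very general principally polarised abelian variety of dimension $g$. By Theorem \ref{theoremES} and Lemma \ref{lemmaclasses}(3), $p$ divides $e(A_0)$. Let $a_i,b_i$ be a symplectic basis of $H_1(A_0,\Z)$. The sublattice generated by the $a_i$ and the $(d_i/d_1) b_i$ defines an isogeny $A_1 \rightarrow A_0$ of degree prime to $p$. The pull-back of $d_1 \Theta$ has type $(d_1|\ldots|d_g)$, and $p$ divides $e(A_1)$ by property (c).
$\square$

\medskip

{\bf Remark.}
Let $H$ be ample on $M \times \hat M$. For $N \gg 0$ the class $c_1(\sP)+pNH$ is a polarisation of degree prime to $p$. Hence $M \times \hat M$ has an isogeny of degree prime to $p$ onto a principally polarised abelian variety of dimension $2p+2$. Multiplying by elliptic curves and using Lemmas \ref{lemmaspecialisation} and \ref{lemmaclasses}(3), we recover Theorem \ref{theoremES} for $g \geq 2p+2$ without using matroids.

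\subsection{Proof of Corollary \ref{corollaryjacobians}}

Every product of $g$ elliptic curves is a limit of hyperelliptic Jacobians, and every hyperelliptic Jacobian of dimension five is a limit of intermediate Jacobians of cubic threefolds \cite{Co82}. Consider the closure of the locus of Jacobians, respectively of intermediate Jacobians; in the latter case set $g=5$ and $p=3$. Let $S$ be an irreducible component of its preimage in the moduli space of principally polarised abelian varieties with full level $3p$ structure.

The universal family over $S$ has constant $p$-torsion, and one of its fibres is a product of elliptic curves with algebraically independent $j$-invariants. Theorem \ref{maintheorem} and Lemma \ref{lemmaspecialisation} show that the very general fibre $J$ has a point $P$ of order $p$ such that $p$ divides $e(J/\langle P \rangle)$. In both cases the monodromy group acts on $J[p]$ through the full symplectic group (see \cite{Be86} for cubics), so this holds for every point of order $p$.

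For a Jacobian, $e(J/\langle P \rangle)$ divides $p$ by property (c), and we are done.

For a cubic threefold, twice the minimal curve class is algebraic because $J(X)$ is a Prym variety, while no odd multiple is algebraic by \cite{EGFS25}. Hence $e(J(X))=2$ by Lemma \ref{lemmaclasses}(3). By property (c), $e(J(X)/\langle P \rangle)$ is even and divides $6$. Since it is divisible by $3$, it equals $6$.
$\square$

\section{Appendix: the range of the obstruction}

The family of Subsection \ref{subsectionfamily} has relative dimension $p+1$. No family of smaller dimension can be used in Theorem \ref{theoremcriterion}.

\begin{proposition}
In the situation of Theorem \ref{theoremcriterion}, let $g$ be the relative dimension of $\sA$. If the characteristic is zero or is a prime $p \geq g$, then the edge map (\ref{formulaedge}) is injective.
\end{proposition}

{\bf Proof.}
We must show that the differentials $d_r: E_r^{n-r,r} \rightarrow E_r^{n,1}$ vanish for $2 \leq r \leq g$. We use Lieberman's trick. Multiplication by an integer $a$ on $\sA$ acts on the spectral sequence, and it acts on $R^j \pi_* \sO_{\sA}=\bigwedge^j R^1 \pi_* \sO_{\sA}$ by $a^j$. Hence $(a^r-a) d_r=0$. In characteristic zero we take $a=2$. In characteristic $p$ we take a primitive root modulo $p$, and get $d_r=0$ for $2 \leq r \leq p-1$.

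There remains the case $r=g=p$. By Grothendieck duality, the zero section defines a morphism $\sO_B \rightarrow R\pi_* \omega_{\sA/B}[g]$ that is a section of the trace map. Since $\omega_{\sA/B}$ is the pull-back of a line bundle on $B$, the truncation map $R\pi_* \sO_{\sA} \rightarrow R^g \pi_* \sO_{\sA}[-g]$ has a section. Thus all the differentials leaving the top row vanish.
$\square$

\begin{thebibliography}{BdGF23}

\bibitem[Be86]{Be86}
A.~Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, in: Lecture Notes in Math. 1194, Springer, 1986.

\bibitem[BdGF23]{BdGF23}
T.~Beckmann, O.~de Gaay Fortman, Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties, Compos. Math. 159 (2023).

\bibitem[Bh12]{Bh12}
B.~Bhatt, Derived splinters in positive characteristic, Compos. Math. 148 (2012).

\bibitem[BLR90]{BLR90}
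S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, {\em N\'eron models}, Springer, 1990.

\bibitem[CG72]{CG72}
C.~H.~Clemens, P.~A.~Griffiths, The intermediate Jacobian of the cubic threefold, Ann. of Math. 95 (1972).

\bibitem[Co82]{Co82}
A.~Collino, The fundamental group of the Fano surface I, II, in: Lecture Notes in Math. 947, Springer, 1982.

\bibitem[Deb95]{Deb95}
O.~Debarre, Minimal cohomology classes and Jacobians, J. Algebraic Geom. 4 (1995).

\bibitem[dJ96]{dJ96}
A.~J.~de Jong, Smoothness, semi-stability and alterations, Publ. Math. IH\'ES 83 (1996).

\bibitem[EGFS25]{EGFS25}
P.~Engel, O.~de Gaay Fortman, S.~Schreieder, Matroids and the integral Hodge conjecture for abelian varieties, arXiv:2507.15704.

\bibitem[ES26]{ES26}
P.~Engel, S.~Schreieder, On the degree of subvarieties on abelian varieties, arXiv:2606.31894.

\bibitem[FC90]{FC90}
G.~Faltings, C.-L.~Chai, {\em Degeneration of abelian varieties}, Springer, 1990.

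\bibitem[HH90]{HH90}
M.~Hochster, C.~Huneke, Tight closure, invariant theory, and the Brian\c{c}on--Skoda theorem, J. Amer. Math. Soc. 3 (1990).

\bibitem[H\"o10]{Ho10}
A.~H\"oring, Minimal classes on the intermediate Jacobian of a generic cubic threefold, Commun. Contemp. Math. 12 (2010), arXiv:0802.0978.

\bibitem[KM85]{KM85}
N.~Katz, B.~Mazur, {\em Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.

\bibitem[MB81]{MB81}
L.~Moret-Bailly, Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$, Ast\'erisque 86 (1981).

\bibitem[Mu70]{Mu70}
D.~Mumford, {\em Abelian varieties}, Oxford University Press, 1970.

\bibitem[Pe23]{Pe23}
A.~Petrov, Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator, arXiv:2302.11389.

\bibitem[RS22]{RS22}
D.~R\"ossler, S.~Schr\"oer, Moret-Bailly families and non-liftable schemes, Algebr. Geom. 9 (2022).

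\bibitem[Vo17]{Vo17}
C.~Voisin, On the universal $CH_0$ group of cubic hypersurfaces, J. Eur. Math. Soc. 19 (2017).

\bibitem[Vo24]{Vo24}
C.~Voisin, Cycle classes on abelian varieties and the geometry of the Abel--Jacobi map, Pure Appl. Math. Q. 20 (2024).

\end{thebibliography}

\end{document}
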